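# Height zeta functions of spherical varieties

Claude

*Autonomous unpublished manuscript*

**Contents.** Introduction · Notations and conventions · 1. Measures invariant under an expanding group · 2. Spherical cones · 3. Application to spherical varieties · Appendix. Polynomial sequences on nilmanifolds

## Introduction

This article concerns the complete asymptotic expansion of the number of rational points of bounded height on a spherical variety.

Let $X$ be a smooth projective variety over $\mathbf Q$, $L$ a big line bundle with a height $H_L$, and $U$ a suitable open subset. Let $N_U(L,H)$ be the number of $x\in U(\mathbf Q)$ with $H_L(x)\le H$. The conjectures of Batyrev, Manin and Peyre [BM, Pe] predict
$$N_U(L,H)\sim \Theta\,H^{a(L)}(\log H)^{b(L)-1}.\tag{$*$}$$
Here $a(L)$ is the least $a$ such that $aL+K_X$ lies in the effective cone, and $b(L)$ is the codimension of the smallest face containing that class. The strong form of the problem asks that $\sum H_L(x)^{-s}$ continue to the left of $a(L)$, with polynomial growth in vertical strips. This gives
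$$N_U(L,H)=H^{a(L)}P(\log H)+O(H^{a(L)-\delta}),\qquad \deg P=b(L)-1,\quad \delta>0.\tag{$**$}$$

Meromorphic continuation is known for flag varieties [FMT], toric varieties [BT], horospherical varieties [ST] and wonderful compactifications of adjoint groups [STT]. Chambert-Loir and Tschinkel [CLT] obtained the bounds in vertical strips in the toric and horospherical cases. They also showed that the strong form for the anticanonical height, assumed with twists by Hecke characters, ascends from a base to its toric fibrations. Each of these proofs rests on an explicit spectral expansion.

For other families of spherical varieties, the known results concern the leading term [GO, BBDG]. The most general one is due to Takloo-Bighash, Tanimoto and Tschinkel [TTT]. Over any number field, they prove $(*)$ for $L=-K_X$ on compactifications of $G/H$, where $G$ is semisimple and simply connected, $H$ is connected reductive and $[H,H]$ is spherical. They also treat compactifications of solvable groups. Their formula has no error term.

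Here we consider a smooth projective variety $X$, spherical under a split connected reductive $\mathbf Q$-group $G_0$, and the open orbit $U$ of a Borel subgroup. We assume that $X$ is *split*: its geometric Borel-stable prime divisors are defined over $\mathbf Q$. We also impose a condition on the set $\Sigma$ of spherical roots.

> **(S)** For each simple root $\alpha$, one has $2\alpha\notin\Sigma$. If $\alpha\in\Sigma$, then $\alpha$ lies in the support of no other element of $\Sigma$.

The second clause is automatic if $G_0$ is simply laced, or if $X$ is wavefront (Remark 2.1.3). The generic stabilizer need not be connected or reductive. Condition (S) holds, for example, for all two-sided compactifications of split reductive groups, and for all split compactifications of $(\mathrm{GL}_n\times\mathrm{GL}_{n+1})/\mathrm{GL}_n$.

For such $X$ we prove in §3.2 that the height zeta function in several variables is meromorphic on a tube over a neighbourhood of the shifted effective cone. It has at most simple poles along the facets, and polynomial growth (Theorem 3.2.3). We deduce that **formula $(**)$ holds for every big line bundle, with Peyre's constant when $L=-K_X$** (Corollary 3.2.4).

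We do not treat other number fields, and we do not compute $\delta$. The first clause of (S) cannot simply be dropped: for $\mathrm{Hilb}^2(\mathbf P^2)$, a dense thin set has to be removed [LR]. The second clause is a limitation of the method.

The lower coefficients of $P$ come from the faces of the cone of heights, so we need a count with a power saving along every face. We work on the spectrum of the Cox ring. Once the coordinates attached to the colours are fixed, the integral points depend polynomially on the remaining coordinates, modulo a unipotent group. A partition lemma in the style of Green and Tao [GT] then allows us to make those coordinates highly divisible by a large prime $\ell$ without changing the normalized count. This moves the points $\ell$-adically close to a boundary orbit, whose stabilizer contains a unipotent group that is expanding in the sense of Shah and Weiss [SW].

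Section 1 turns approximate invariance under such a group into equidistribution. Its plan, a gain of dimension followed by the spectral gap, is that of [V, BHZ, Lin]; the Brascamp–Lieb inequality is used for this purpose in [Lin]. Section 2 contains the count on Cox rings, and Section 3 the study of the zeta function.

## Notations and conventions

The letters $A$ and $\delta$ denote large and small positive constants, which may change from line to line. They depend only on data declared fixed. A bound containing $\varepsilon$ holds for each small $\varepsilon>0$, with an implied constant depending on it.

We give $\mathbf Z_p$ volume $1$ and $\mathbf R$ the Lebesgue measure, and we identify a volume form with the associated local measures. Adelic metrics are Lipschitz at infinity, locally constant at finite places, and given by a model at almost all places.

## 1. Measures invariant under an expanding group

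The result of this section is used only in the proof of Theorem 2.5.2.

### 1.1. Statement of the theorem

Fix a split simply connected semisimple group $G$ over $\mathbf Z$, and a product $G_1\neq1$ of some of its simple factors. Put $\mathfrak g=\operatorname{Lie}G_1$. Let $m$ be the invariant probability measure on $[G]=G(\mathbf A)/G(\mathbf Q)$.

**Definition 1.1.1.** Let $V\subset G_1$ be a unipotent $\mathbf Q$-subgroup with Lie algebra $\mathfrak v$, and let $\lambda$ be a $\mathbf Q$-cocharacter of $G_1$ normalizing $V$. The pair $(\lambda,V)$ is *expanding* if:

- $V$ projects nontrivially to each simple factor of $G_1$;
- the sum of the weights of $\lambda$ is positive on every proper subspace of $\mathfrak g_{\overline{\mathbf Q}}$ that contains $\mathfrak v$ and is stable under $\lambda$ and $V$.

**1.1.2.** For a prime $\ell$, put $K=G(\mathbf Z_\ell)$. Let $K_k\subset K$ consist of the elements whose $G_1$-component is $1$ modulo $\ell^k$. Let $G[k]$ be the set of $g\in G(\mathbf Q_\ell)$ with $\|\operatorname{Ad}g^{\pm1}\|\le\ell^k$. If $\Lambda$ is a compact open subgroup and $\mu$ a measure on $[G]$, then $\Lambda\mu$ denotes the average of the $\Lambda$-translates of $\mu$.

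**Theorem 1.1.3.** *Fix an expanding pair $(\lambda,V)$. There exist $k_0$ and $\delta>0$ with the following property for all large primes $\ell$. Let $\phi$ be a $K$-invariant function on $[G]$, with $|\phi|\le1$, supported in a compact set $Z$ and orthogonal to the $G_1(\mathbf A)$-invariant functions. Let $\mu$ be a positive Radon measure on $[G]$ such that:*

*(a) for each $u\in V(\mathbf Q_\ell)\cap G[k_0]$ there is $b\in K_{k_0}$ with $u\mu=b\mu$;*

*(b) for each $g\in G[k_0]$ one has $K(g\mu)\le m$ on $G[k_0]Z$.*

*Then $|\mu(\phi)|\ll\ell^{-\delta}$.*

### 1.2. Proof of the theorem

We use two known results.

*The Brascamp–Lieb inequality* [Ch, Theorem 1.1]. Let $E_j$ be finitely many subspaces of a finite $\mathbf F_\ell$-vector space, and let $0<\theta\le1$. Suppose that $\theta\sum_j\operatorname{codim}(E+E_j)\le\operatorname{codim}E$ for all subspaces $E$. If each $f_j\ge0$ is $E_j$-invariant and has mean $1$, then $\prod f_j^\theta$ has mean at most $1$.

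*The spectral gap* ([Oh] in rank at least two, [GJ] for $\mathrm{SL}_2$). Let $G'$ be a simple factor of $G$. Let $\phi,\phi'\in L^2([G])$ be $G'(\mathbf Z_\ell)$-invariant and orthogonal to the $G'(\mathbf A)$-invariant functions. Then, uniformly in $\ell$ and $g\in G'(\mathbf Q_\ell)$,
$$|\langle g\phi,\phi'\rangle|\ll\|\operatorname{Ad}g\|^{-\delta}\|\phi\|_2\|\phi'\|_2 .$$

Put $d=\dim\mathfrak g$. Let $r\geq 1$ be an integer bounding the absolute values of the weights of $\lambda$ on $\mathfrak g$, and let $\mathfrak g_{\le j}$ be the sum of the weight spaces of weight at most $j$. Set $\nu=d+d^2+rd^3$ and $\theta=1/(\nu r-1)$.

**Lemma 1.2.1.** *For all but a proportion $O(1/\ell)$ of the tuples $(h_i)\in V(\mathbf Z_\ell)^\nu$, every subspace $E\supset\mathfrak v$ of $\mathfrak g(\mathbf F_\ell)$ satisfies*
$$\theta\sum_{i=1}^\nu\sum_{j=-r}^{r-1}\operatorname{codim}(E+h_i^{-1}\mathfrak g_{\le j})\le\operatorname{codim}E .$$

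Such tuples will be called *good*.

*Proof.* Let $w(E)$ be the highest weight occurring in $\bigwedge^{\dim E}E$. Passing to the graded space of $E$ gives
$$\sum_{j=-r}^{r-1}\operatorname{codim}(E+\mathfrak g_{\le j})=r\operatorname{codim}E-w(E).$$
The proper subspaces $E\supset\mathfrak v$ with $w(hE)\le0$ for all $h\in V$ form a closed subset of the Grassmannians, stable under $\lambda$ and $V$. By Borel's fixed point theorem and Definition 1.1.1, it is empty in characteristic zero. Hence it is empty modulo every large $\ell$.

For each proper $E\supset\mathfrak v$ over $\mathbf F_\ell$, the $h$ with $w(hE)\le0$ thus lie on a hypersurface of bounded degree, and have proportion $O(1/\ell)$. There are $O(\ell^{d^2})$ subspaces. So, outside a proportion $O(1/\ell)$ of tuples, each such $E$ has $w(h_iE)\le0$ for at most $d^2$ indices. Since $w\ge-rd$, this gives $\sum_iw(h_iE)\ge d\ge\operatorname{codim}E$. ∎

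**1.2.2. Densities.** Let $n>4r$ be an even integer, to be chosen at the end, and put $k_0=2rn^2+2n$. Put $a=\lambda(\ell)^{-1}$, and for $0\le t\le n^2$ let
$$\mu_t=a^{-t}\mu,\qquad Z_0=G[n]Z,\qquad Z_{t+1}=Ka^{-1}Z_t .$$
By (b), $\mu_t(Z_t)\le1$. For a group $K_{2n}\subset\Lambda\subset K$, the measure $\Lambda\mu_t$ has a density $\rho_t(\Lambda)$ on $Z_t$. Write $D_t(\Lambda)=\log_\ell\rho_t(\Lambda)$.

By (a), $K_{2n}\mu_t$ is invariant under $V(\mathbf Z_\ell)$. Hence, for $h\in V(\mathbf Z_\ell)$, $r<k\le n$ and $ahz\in Z_t$,
$$D_t(K_k)(ahz)=D_{t+1}(h^{-1}a^{-1}K_kah)(z).\tag{1}$$

Say that a property holds *typically* if it fails on a subset of $Z_t$ of $\mu_t$-measure $O_n(\ell^{-c})$, for some $c=c(n)>0$. Write $\lesssim$ for an inequality that holds typically, up to an additive $O(1/n)$.

If $g\ge0$ is $\Lambda$-invariant and $\int_{Z_t}g\,dm\le1$, the set where $\rho_t(\Lambda)<\ell^{-1/n}g$ has $\mu_t$-measure at most $\ell^{-1/n}$. Thus $\log_\ell g\lesssim D_t(\Lambda)$. We apply this three times, omitting $t$.

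First, taking $g=1$ and $g=\rho(\Lambda)$, we get for $\Lambda'\subset\Lambda$
$$0\lesssim D(\Lambda)\lesssim D(\Lambda')\le D(\Lambda)+\log_\ell[\Lambda:\Lambda'],\qquad D(K)\le0.\tag{2}$$
Second, if $\Lambda_2$ is normal in $K$, the function $\rho(\Lambda_1)\rho(\Lambda_2)/\rho(\Lambda_1\Lambda_2)$ has integral at most $1$, as one sees by averaging over $\Lambda_1$. Therefore
$$D(\Lambda_1)-D(\Lambda_1\Lambda_2)\lesssim D(\Lambda_1\cap\Lambda_2)-D(\Lambda_2).\tag{3}$$
Third, identify $K_k/K_{k+1}$ with $\mathfrak g(\mathbf F_\ell)$. For a subspace $E$, let $K_{k,E}$ be its inverse image, and put $D(k,E)=D(K_{k,E})-D(K_k)$. Along each $K_k$-orbit, $\rho(K_{k,E})/\rho(K_k)$ defines a function on $\mathfrak g(\mathbf F_\ell)$ of mean $1$, invariant under $E+\mathfrak v$. For a good tuple, the Brascamp–Lieb inequality on $\mathfrak g/\mathfrak v$ allows us to take
$$g=\rho(K_k)\prod_{i,j}\big(\rho(K_{k,h_i^{-1}\mathfrak g_{\le j}})/\rho(K_k)\big)^\theta .$$
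This gives
$$\sum_{i,j}D(k,h_i^{-1}\mathfrak g_{\le j})\lesssim(\nu r-1)\big(D(K_{k+1})-D(K_k)\big).\tag{4}$$

**Lemma 1.2.3.** *Typically $D_0(K_{n/2})\le A_0$, where $A_0$ does not depend on $n$.*

*Proof.* All additive errors below are uniform in $n$. Put $S_t=\sum_{r<k\le n}D_t(K_k)$.

The group $\Lambda=h^{-1}a^{-1}K_kah$ lies between $K_{k+r}$ and $K_{k-r}$. The image of $\Lambda\cap K_{k+j}$ in $\mathfrak g(\mathbf F_\ell)$ is $h^{-1}\mathfrak g_{\le j}$. Applying (3) to $\Lambda K_{k+j+1}$ and $K_{k+j}$, and summing over $j$, we obtain
$$D(\Lambda)\lesssim D(K_{k-r})+\sum_{j=-r}^{r-1}D(k+j,h^{-1}\mathfrak g_{\le j}).$$
Sum this over $r<k\le n$, at time $t+1$, and average over a good tuple. By (2), shifting a range of summation in the last term costs $O(1)$, and
$$\sum_kD(K_{k-r})=S_{t+1}-rD(K_n)+O(1).$$
By (4), the remaining terms contribute at most $(r-1/\nu)D(K_n)+O(1)$. By (2) again, $S_{t+1}\le nD(K_n)+O(1)$. With (1), we conclude that for typical $z$ such that all $ah_iz$ lie in $Z_t$,
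$$\frac1\nu\sum_iS_t(ah_iz)\le\Big(1-\frac1{\nu n}\Big)S_{t+1}(z)+A_1.\tag{5}$$

Suppose that $S_{t+1}\le\beta$ typically. Let $\mathcal B\subset Z_t$ be the set where $S_t>(1-1/\nu n)\beta+A_1$. For every $h\in V(\mathbf Z_\ell)$ we have $\mu_t(\mathcal B)=\mu_{t+1}((ah)^{-1}\mathcal B)$. By Hölder's inequality, $\mu_t(\mathcal B)^\nu$ is at most the mean, over all tuples, of $\mu_{t+1}\big(\bigcap_i(ah_i)^{-1}\mathcal B\big)$. This mean is $O_n(\ell^{-c})$, by (5) and Lemma 1.2.1. Hence $S_t\le(1-1/\nu n)\beta+A_1$ typically.

Starting from $S_{n^2}\ll n^2$, we find $S_0\le A_1\nu n+O(n^2e^{-n/\nu})$ typically. The lemma follows from (2). ∎

**1.2.4. End of the proof.** Choose $\xi\in\mathfrak v$ with a nonzero component in every simple factor of $G_1$. Let $\widetilde\phi(z)$ be the mean of $\phi(\exp(s\xi)z)$ over $s\in\ell^{-k}\mathbf Z_\ell$. Here $k=\lfloor c_1n\rfloor$, with $c_1>0$ so small that $\exp(s\xi)\in G[n/4]$.

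The function $\widetilde\phi$ is $K_{n/2}$-invariant and supported in $Z_0$. By (a), $\mu(\widetilde\phi)=\mu(\phi)$. Write $\phi$ as an orthogonal sum of $K$-invariant functions, each orthogonal to the invariants of one simple factor of $G_1$. The spectral gap gives $\|\widetilde\phi\|_2\ll\ell^{-c_2k}$, with $c_2>0$ independent of $n$. By Lemma 1.2.3,
$$|\mu(\phi)|\ll\ell^{A_0-c_2k}+\ell^{-c}.$$
It remains to take $n$ large. ∎

## 2. Spherical cones

In this section we count integral points on the spectrum of the Cox ring of $X$ and on certain quotients of it. The result is Theorem 2.5.2.

### 2.1. Preliminaries

**2.1.1. The Cox ring.** Let $(D_i)_{i\in I}$ be the Borel-stable prime divisors of $X$. Let $R$ be the Cox ring and $Y=\operatorname{Spec}R$. Let $G$ be the simply connected cover of the derived group of $G_0$, with Borel subgroup $TN$ and simple roots $S$. The action on $X$ lifts to an action of $\widetilde G=G\times C$ on $Y$, where $C$ is a split torus containing the Néron–Severi torus. Put $\widetilde T=T\times C$ and $\widetilde B=\widetilde TN$.

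We recall the following facts [Br, §4], [Lu], [Ti, §30]. The ring $R$ is finitely generated and factorial, and its units are constant. One has $R^N=\mathbf Q[x_i:i\in I]$, where the canonical sections $x_i$ are prime and have linearly independent $\widetilde T$-weights. Thus $R=\bigoplus_{n\in\mathbf N^I}R_n$, where $R_n$ is the simple module generated by $x^n$. Let $\varpi_i$ be the $T$-weight of $x_i$, and define $\chi_i$ by $x_i(\tau y)=\chi_i(\tau)x_i(y)$ for $\tau\in C$.

A simple root $\alpha$ *moves* $i$ if $\langle\varpi_i,\alpha^\vee\rangle>0$. Since $2\alpha\notin\Sigma$, this number is then $1$. So $x_i$ and a conjugate $b_i$, depending on $\alpha$, span a standard representation of the subgroup $\mathrm{SL}_2^\alpha$.

A root moves at most two indices, and it moves two exactly when it belongs to $\Sigma$. In that case $m_\alpha=x_ib_{i'}-x_{i'}b_i$ is a highest weight vector. It is nonzero by factoriality, hence a multiple of a monomial.

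Let $\Delta$ be the set of indices moved by some root, and put $J=I\setminus\Delta$. The $x_j$ with $j\in J$ are $G$-invariant.

For $S'\subset S$, let $N_{S'}$ be the unipotent radical of the corresponding standard parabolic subgroup, and put $Y_{S'}=\operatorname{Spec}R^{N_{S'}}$. All of the above holds for $Y_{S'}$. One replaces $G$ by the derived group of the Levi subgroup, and $C$ by its product with the connected centre of the Levi subgroup. We call these finitely many varieties the *cones* of $X$. **In the rest of §2, $Y$ is any cone, and $G,C,S,R,\Delta,J$ refer to it.**

**Lemma 2.1.2.** *Suppose that $\alpha$ moves two indices, and that $x_j$ divides $m_\alpha$ for some $j\in J$. If $R_{n''}\subset R_nR_{n'}$ and $\alpha$ occurs in the $T$-weight of $x^{n+n'-n''}$, then $n''_j>0$.*

*Proof.* The function $x^{n+n'-n''}$ is a Borel eigenfunction on $X$. Its weight is $\sum t_\sigma\sigma$ with $\sigma\in\Sigma$ and $t_\sigma\ge0$ [K1, §5]. This weight is a combination of roots in $S$, so only spherical roots supported in $S$ occur. By (S), $t_\alpha>0$.

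Let $v_j(\sigma)$ be the order along $D_j$ of the eigenfunction of weight $\sigma$. Then $v_j(\alpha)<0$, since $x_j$ divides $m_\alpha$. Moreover $v_j(\sigma)\le0$ whenever $\sigma$ is supported in $S$. If $D_j$ is $G_0$-stable, this is the definition of $\Sigma$. Otherwise $D_j$ is a colour moved by no root of $S$, and by [Lu] there are two cases:

- $v_j$ is the restriction of $\beta^\vee$, for a simple root $\beta\notin S$;
- the only spherical roots on which $v_j$ is positive are simple roots moving $D_j$.

The inequality holds in both. Hence $n''_j=n_j+n'_j-\sum t_\sigma v_j(\sigma)>0$. ∎

**Remark 2.1.3.** This is the only use of the second clause of (S). Suppose that a simple root $\alpha\in\Sigma$ lies in the support of another $\sigma\in\Sigma$. Then $\alpha$ moves a colour and $\langle\sigma,\alpha^\vee\rangle\le0$. The list of spherical roots [Ti, §30] excludes this in simply laced type. If $X$ is wavefront, some antidominant coweight is negative on $\alpha$ and zero on $\sigma$, which excludes it again.

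**2.1.4. Coordinates.** We use the local structure theorem [K2, Theorem 2.3]. Let $F\in R$ be a highest weight vector, and let $P$ be the stabilizer of its line. Then
$$Y_F\simeq P_u\times\operatorname{Spec}R^{P_u}[1/F],$$
where the second factor is embedded as a subvariety stable under $C$ and the Levi subgroup.

Take $F=\prod_{i\in\Delta}x_i$, and keep the name $P$ for this parabolic subgroup. Then $R^{P_u}=R^N$, and we obtain
$$W:=Y_F\simeq P_u\times\mathbf A^J\times\mathbf G_m^\Delta,\qquad y=n\,\sigma(x),$$
with $\sigma$ equivariant under $\widetilde T$. Put $\Pi=\prod_{i\in I}x_i$, $Y^\bullet=\{\Pi\neq0\}$ and $Y^\circ=GY^\bullet$. The last two are the open orbits of $\widetilde B$ and $\widetilde G$.

The smooth locus of $Y$ carries a nowhere vanishing volume form $\omega$. It is $G$-invariant, and $C$ multiplies it by a character $\chi$. We normalize it as $\omega=x^{\mathbf a}\,dn\prod dx_i/x_i$. Then $\mathbf a_j=1$ for $j\in J$, and $\chi=\prod\chi_i^{\mathbf a_i}$. Local integrals on $Y$ are taken with respect to $\omega$.

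**Lemma 2.1.5.** *For each $i\in\Delta$ there is an open subset*
$$W_i\simeq\Phi_i\times\mathbf A^{J\cup\{i\}}\times\mathbf G_m^{\Delta\setminus\{i\}}$$
*of $Y$, the last two projections being given by $x$. Here $\Phi_i$ is an affine space, or the product of one with $\mathbf G_m$.*

*Proof.* Suppose that every root moving $i$ also moves another index. Then $F/x_i$ defines the same parabolic subgroup as $F$. We take $W_i=Y_{F/x_i}$ and $\Phi_i=P_u$.

Otherwise choose $\alpha$ moving only $i$. On $W$ we have $b_i(n\sigma(x))=b_i(\sigma(x))\pm n_\alpha x_i$, where $n_\alpha$ is the $\alpha$-coordinate of $n$. So $b_i$ may replace $n_\alpha$ as a coordinate. Let $W_i$ be the translate of $W$ by the Weyl element of $\mathrm{SL}_2^\alpha$. This element exchanges $x_i$ and $b_i$ up to sign, and fixes the other $x_{i'}$. ∎

**2.1.6. Models and volumes.** Fix an integer $M_0\ge2$ such that these constructions, for all the cones, extend over $\mathbf Z[1/M_0]$. Fix an equivariant embedding of $Y$ in a vector space.

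Let $\Gamma_0\subset G(\mathbf Z)$ be the set of words of bounded length in the root elements $u_{\pm\alpha}(\pm1)$, $\alpha\in S$. By Zariski density, we can take the bound so large that the functions $\Pi\circ\gamma$, $\gamma\in\Gamma_0$, span a $G$-module. For $r\ge2$, with $r\ge p$ if $v=p$, put
$$Y_v(r)=\{y\in Y(\mathbf Q_v):\ \|y\|_v\le r,\ \max_{\gamma\in\Gamma_0}|\Pi(\gamma y)|_v\ge1/r\}.$$
Let $\mathcal K_v$ be $G(\mathbf Z_p)$, or a fixed compact neighbourhood of $1$ in $G(\mathbf R)$. Uniformly in $v$,
$$\operatorname{vol}Y_v(r)\le r^A,\qquad\int_{\mathcal K_v}|\Pi(gy)|_v^{-\delta}\,dg\le r^A\quad(y\in Y_v(r)).\tag{6}$$
The first bound is read off in the coordinates $(n,x)$. The second follows, on translates of the big cell, from the sublevel set estimate for polynomials of bounded degree [KT]: on the unit ball, the set where $|f|<\epsilon\sup|f|$ has measure $O(\epsilon^{c})$.

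### 2.2. Test functions

For $p\nmid M_0$, let $f_p^0$ be the characteristic function of
$$W(\mathbf Z_p)\ \cup\ \bigcup_{i\in\Delta}\{y\in W_i(\mathbf Z_p):v_p(x_i)=1\}.$$
It is $\widetilde B(\mathbf Z_p)$-invariant. Its integral over a fibre of $x$, for the form $\omega/dx$, is at most $1$. This integral is $1$ if $x\in\mathbf Z_p^I$ and $v_p(F)=0$, is $1+O(1/p)$ if $x\in\mathbf Z_p^I$ and $v_p(F)=1$, and vanishes otherwise.

**Definition 2.2.1.** A *system of weights* is a family $(f_p)_{p\nmid M_0}$ of nonnegative $\widetilde G(\mathbf Z_p)$-invariant functions on $Y^\circ(\mathbf Q_p)$, supported in $Y(\mathbf Z_p)$ and equal to $1$ on $Y^\bullet(\mathbf Z_p)$, such that for some $\delta>0$
$$\int|f_p-f_p^0|\,|\Pi|_p^{-\delta}\ll p^{-1-\delta}.\tag{7}$$

The union of $W$ and the $W_i$ has a complement of codimension at least two. Other choices in Lemma 2.1.5 therefore change $f_p^0$ on a set of volume $O(p^{-2})$. By Hölder's inequality they do not affect (7).

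**Lemma 2.2.2.** *Let $\pi:Y\to Y_{S'}$ be the projection, and let $\pi_*$ be integration along its fibres against the quotient of the two volume forms. If $(f_p)$ is a system of weights, so is $(\pi_*f_p)$.*

*Proof.* Only (7) needs an argument. Since $\Pi$ factors through $\pi$, it suffices to compare $\pi_*f_p^0$ with the corresponding function $f_p^{0\prime}$ of $Y_{S'}$. They agree where $v_p(\Pi)=0$. The region $v_p(\Pi)\ge2$ contributes $O(p^{-2+2\delta})$.

Consider a fibre of $x$ on which $v_p(\Pi)=v_p(x_i)=1$. If a root of $S'$ moves only $i$, use it to define both charts; the two functions then agree. Otherwise the integral points of this fibre in $Y_{S'}$ form a single orbit, of volume $1$, under the integral unipotent group. On it $f_p^{0\prime}=1$, while $\pi_*f_p^0$ is a constant $1+O(1/p)$. These fibres contribute $O(p^{-2+\delta})$. ∎

**Definition 2.2.3.** Let $M$ be a multiple of $M_0$. A function $\varphi$ on $Y^\bullet(\mathbf R)\times\prod_{p\mid M}Y^\bullet(\mathbf Q_p)$ has *complexity* $M$ if, in the coordinates $(\log n,x,1/x)$:

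- it vanishes unless the real coordinates are bounded by $M$ and the $p$-adic ones lie in $M^{-1}\mathbf Z_p$;
- it depends on the $p$-adic coordinates only modulo $M$;
- it is bounded by $M$, and is $M$-Lipschitz in the real coordinates.

Fix a system of weights. For $\tau\in C(\mathbf R)^0$, the associated *test function* is
$$f(y)=\chi(\tau)^{-1}\varphi\big(\tau^{-1}y_\infty,(y_p)_{p\mid M}\big)\prod_{p\nmid M}f_p(y_p),$$
where $\varphi$ is extended by zero. The same formula with $f_p^0$ in place of $f_p$ defines an *elementary function*. For $\ell\nmid M$, we write $f[\psi]$ for the function obtained by replacing the factor at $\ell$ with $\psi$.

**2.2.4. The counting problem.** Fix $\eta>0$ and a partition $I=I^0\sqcup I^+$ with $I^0\subset J$ and $I^+\ne\emptyset$. Put $J^+=J\cap I^+$. We assume that a cocharacter $w$ of $C$ satisfies
$$\langle\chi_i,w\rangle=0\quad(i\in I^0),\qquad\langle\chi_i,w\rangle>0\quad(i\in I^+).\tag{8}$$
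Let $Q\ge2$. We assume that the numbers $Q_i=\chi_i(\tau)$ satisfy
$$Q_i=1\quad(i\in I^0),\qquad Q^\eta\le Q_i\le Q\quad(i\in I^+).$$
Let $s\in(\mathbf Z[1/M]^\times)^{I^0}$. Let $Y_s$ be the $G$-stable fibre $x_{I^0}=s$ of $Y^\circ$, with the form $\omega/dx_{I^0}$. Put
$$\mathcal N(f)=\sum_{y\in Y_s(\mathbf Q)}f(y),$$
and let $\mathcal V(f)$ be the product of the local integrals of $f$ on $Y_s$. It does not depend on $\tau$.

For $p\nmid M$, the integral on $Y_s$ of a nonnegative $\widetilde T(\mathbf Z_p)$-invariant function is at most a constant times its integral on $Y$. By (7), the factors of $\mathcal V(f)$ at these primes are $1+O(p^{-1-\delta})$. They are also positive.

### 2.3. Upper bounds

For $h\ge0$ on $Y^\bullet(\mathbf R)$, let $h^+(y)$ be the supremum of $h(by)$ as $b$ runs over a fixed compact symmetric neighbourhood of $1$ in $\widetilde B(\mathbf R)$.

**Lemma 2.3.1.** *Let $M$ be a multiple of $M_0$, and let $h=\prod h_v\ge0$, with each $h_p$ invariant under $\widetilde B(\mathbf Z_p)$. For $p\nmid M$, suppose that $h_p$ is supported in $Y(\mathbf Z_p)$ and equals $1$ on $Y^\bullet(\mathbf Z_p)$. Then*
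$$\sum_{y\in Y^\bullet(\mathbf Q)}h(y)\ll\int h_\infty^+\cdot\prod_{p\mid M}\Big(A\int h_p\Big)\cdot\prod_{p\nmid M}\Big(1+A\int_{|\Pi|_p<1}h_p\Big).$$

*Proof.* Put $I_v(x)=|x^{\mathbf a}|_v\int h_v(n\sigma(x))\,dn$. At infinity, first replace $h_\infty$ by its supremum over a small neighbourhood in $P_u(\mathbf R)$. Since $P_u(\mathbf Q)$ is discrete in $P_u(\mathbf A)$, the product formula shows that the points above a given $x\in(\mathbf Q^\times)^I$ contribute $O(\prod_vI_v(x))$.

Thickening along $\widetilde T(\mathbf R)$ gives $I_\infty(x)\ll\int h_\infty^+$. The function $I_p$ is invariant under the image of $\widetilde T(\mathbf Z_p)$, which has bounded index in $(\mathbf Z_p^\times)^I$. So its maximum over the $x$ with given valuations is at most $A$ times the integral of $h_p$ over the corresponding set. For $p\nmid M$ it equals $1$ on units. Finally, $x$ is determined up to signs by its valuations. ∎

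Before applying this lemma we always multiply by $\prod_v|\Pi|_v^\varepsilon=1$. This makes the last product converge, and costs $Q^{O(\varepsilon)}$ at infinity.

**Lemma 2.3.2.** *(i) For a test function or an elementary function, $\mathcal N(|f|)+\mathcal V(|f|)\ll M^AQ^\varepsilon$.*

*(ii) For a test function $f$, there are elementary functions $f_d$ of complexity $(Md)^A$ such that, for every $D\ge1$, the remainder $g=f-\sum_{d\le D}f_d$ satisfies*
$$\mathcal N(|g|)+\mathcal V(|g|)\ll M^AQ^\varepsilon D^{-\delta}.$$

*(iii) Let $\ell>\max(M,D)$, and let $\psi\ge0$ be $\widetilde B(\mathbf Z_\ell)$-invariant with support in $Y(\mathbf Z_\ell)$. The bounds for $\mathcal N$ hold for $f[\psi]$ and the $f_d[\psi]$, with an extra factor $\int\psi$.*

*Proof.* Part (i) follows from Lemma 2.3.1, (7) and 2.2.4.

For $d$ prime to $M$, define $f_d$ by using the factor $(f_p-f_p^0)\mathbf 1_{v_p(\Pi)=v_p(d)}$ at $p\mid d$, and $f_p^0$ at $p\nmid Md$. Put $f_d=0$ for other $d$. Then $f=\sum_df_d$.

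Consider the integral points with $v_p(\Pi)=k\ge1$. Their coordinates lie in $p^{-Ak}\mathbf Z_p$, and each $\widetilde B(\mathbf Z_p)$-orbit contains a ball of radius $p^{-Ak}$ around each of its points. An invariant function of integral $O(1)$ is therefore $O(p^{Ak})$ there. This bounds the complexity of $f_d$.

The sum $\sum_{d>D}|f_d|$ is at most $D^{-\delta}$ times the function with factors $f_p^0+|f_p-f_p^0||\Pi|_p^{-\delta}$. Lemma 2.3.1, (7) and 2.2.4 give (ii). For (iii), treat $\ell$ as a divisor of $M$ in Lemma 2.3.1. ∎

For a function $\psi$ on $Y^\circ(\mathbf Q_\ell)$, define a function on $[G]$ by
$$\Theta\psi(g)=\sum_{y\in Y_s(\mathbf Q)}f[\psi](gy).$$
The map $\Theta$ commutes with $G(\mathbf Q_\ell)$. Points with $\Pi(y)=0$ may now contribute.

**Lemma 2.3.3.** *Fix $k$ and a compact set $Z\subset[G]$. Let $\kappa>0$ be small enough, and let $M<\ell\le2Q^\kappa$. Let $f\ge0$ be a test function, and let $\psi\ge0$ be $\widetilde G(\mathbf Z_\ell)$-invariant, supported in $Y_\ell(\ell^k)$, with $\int\psi\ll1$. Then $\Theta\psi\ll M^AQ^\varepsilon$ on $G[k]Z$.*

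*Proof.* By reduction theory, a point of $G[k]Z$ is represented by $g_0a$. Here $g_0$ lies in the product of $G(\widehat{\mathbf Z})$ with a fixed compact subset of $G(\mathbf R)$. The element $a\in T(\mathbf R)^0$ satisfies $\ell^{-A}\le\alpha(a)\le1$ for $\alpha\in S$.

We have $f[\psi](g_0y)\le h(y)$ for a product $h=\prod h_v$ of the following form. The factor $h_\infty$ is $M\chi(\tau)^{-1}$ times the characteristic function of $\tau Y_\infty(M^A)$. For $p\mid M$, $h_p$ is the characteristic function of a $\widetilde G(\mathbf Z_p)$-stable subset of $Y_p(|M|_p^{-A})$. The other factors are those of $f[\psi]$. We must bound $\sum h(ay)$.

Conjugation by $a$ keeps a compact subset of $\widetilde B(\mathbf R)$ bounded. Also, $a$ preserves $\omega$, and $|\Pi(y)|\le|\Pi(ay)|$. Lemma 2.3.1 and (6) therefore bound the sum over $Y^\bullet(\mathbf Q)$ by $O(M^AQ^\varepsilon)$.

Now let $y\in Y^\circ(\mathbf Q)$ with $\Pi(y)=0$. Some word in $\Gamma_0$ takes $y$ into $Y^\bullet$. Apply its letters in turn, and let $y'$ be the first point reached in $Y^\bullet$. The last letter applied is some $u_{-\alpha}(\pm1)$, and $b_i(y')=\pm x_i(y')$ for some $i$ moved by $\alpha$. By the product formula,
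$$\prod_v\max(|x_i(y')|_v,|b_i(y')|_v)^{-\delta}=1.$$
Insert this product, and apply Lemma 2.3.1 to the sum over $y'$, for each of the finitely many words and pairs $(\alpha,i)$.

For $p\nmid M\ell$, the locus $x_i\equiv b_i\equiv0\pmod p$ has volume $O(p^{-2})$ in the support of $f_p^0$. Together with (7), this shows that the Euler product still converges. By (6), the other places contribute $O((M\ell)^AQ^\varepsilon Q_i^{-\delta})$. As $i\in\Delta\subset I^+$, we have $Q_i\ge Q^\eta$. For small $\kappa$ the contribution is $O(M^A)$. ∎

### 2.4. Inserting a prime

Fix $e\ge1$ such that the cocharacters of $\widetilde T$ map onto a lattice containing $e\mathbf Z^I$. Fix $k\ge1$, and put
$$\Omega_\ell=\{y\in W(\mathbf Z_\ell):\ v_\ell(x_j)=k\ (j\in J^+),\ \ v_\ell(x_j)=0\ (j\in I^0)\},$$
$$\psi_\ell=\ell^{k|J^+|}\,\mathbf 1_{G(\mathbf Z_\ell)\Omega_\ell}.$$
Let $\mathcal L$ be the set of primes $\ell\equiv-1\pmod{4e}$ in $[Q^\kappa,2Q^\kappa]$.

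**Proposition 2.4.1.** *Fix a sufficiently small $\kappa>0$, and let $Q$ be large. For a test function of complexity $M<Q^\kappa$,*
$$\frac1{|\mathcal L|}\sum_{\ell\in\mathcal L}\big|\mathcal N(f[\psi_\ell])-\mathcal N(f)\big|\ll M^AQ^{-\delta}.$$

*Proof.* Put $\psi_\ell^0=\ell^{k|J^+|}\mathbf 1_{\Omega_\ell}$, so that $\int\psi_\ell^0\le1$. For $y\in\Omega_\ell$, the function $g\mapsto F(gy)$ is nonzero modulo $\ell$ and has bounded degree. So $gy\in\Omega_\ell$ for all but a proportion $O(1/\ell)$ of $g\in G(\mathbf Z_\ell)$. Hence $\int(\psi_\ell-\psi^0_\ell)\ll1/\ell$.

Apply Lemma 2.3.2, with $D$ a small power of $Q$. It is then enough to prove the bound for $\psi_\ell^0$ and for $f$ elementary. We may still assume $M<Q^\kappa$, since otherwise the upper bounds suffice.

Write $x=(q,x')$ with $q=x_{J^+}$, and fix $x'$. Only $O_\kappa(1)$ primes of $\mathcal L$ divide a coordinate of $x'$. For these, the fibre contributes nothing to $\mathcal N(f[\psi_\ell^0])$, and its contribution to $\mathcal N(f)$ is negligible on average over $\ell$. For the other primes, passing from $f$ to $f[\psi_\ell^0]$ multiplies each term by
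$$w_\ell(q)=\prod_{j\in J^+}\ell^k\,\mathbf 1_{v_\ell(q_j)=k}.$$
If $J^+=\emptyset$, we are done. Otherwise split the range of $q$ into classes $q=q_0+M^Az$, where $z$ runs over a box of $\mathbf Z^{J^+}$ with sides at least $Q^{\eta/2}$.

*The sum over a fibre.* Let $f'=\prod_{p\nmid M}f_p^0$ and $K'=\prod_{p\nmid M}P_u(\mathbf Z_p)$. Since $f'$ is $K'$-invariant, the sum of $\chi(\tau)f$ over the rational points above $x$ is
$$\int f'(n\sigma(x))\sum_{\gamma\in P_u(\mathbf Q)\cap K'n}\varphi\big(\tau^{-1}\gamma\sigma(x),\gamma\sigma(x)\big)\,dn.\tag{9}$$
The integral is over the finite adelic points of $P_u$ away from $M$.

We may assume $v_p(F(x))\le1$ for all $p\nmid M$, since otherwise $f'$ vanishes. At each such $p$, the support of $f_p^0$ above $x$ lies in one chart, determined by $x'$. By Lemma 2.1.5, the measure $f'(n\sigma(x))\,dn$ is the image of a measure $d\zeta$ *independent of $q$*, under a map $\zeta\mapsto n_\zeta(q)$ *polynomial in $q$ of bounded degree*. The mass of $d\zeta$ is at most
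$$\prod_{p\nmid M}\prod_i|x_i|_p^{1-\mathbf a_i}\le M^A\chi(\tau)\Big/\prod_iQ_i.\tag{10}$$

Let $\Gamma_M\subset P_u(\mathbf Z)$ be the conjugate of $P_u(\mathbf Z)$ by the value at $M^A$ of a strictly dominant cocharacter. Polynomial maps to $P_u$ whose logarithms have degree at most $Aj$ in the root spaces of height $j$ form a unipotent $\mathbf Q$-group. Strong approximation in this group gives, for each $\zeta$, a rational polynomial map $g_\zeta$ of bounded degree such that, for all integral $z$:

- $g_\zeta(z)\in K'n_\zeta(q)$;
- $g_\zeta(z)$ lies in the closure of $\Gamma_M$ at each $p\mid M$.

In (9), write $\gamma=\gamma'g_\zeta(z)$ with $\gamma'\in P_u(\mathbf Z[1/M])$. For $A$ large, the dependence on $z$ at the primes $p\mid M$ disappears. The inner sum becomes
$$\Psi\big(\Gamma_Mg_\zeta(z),(q_j/Q_j)_j\big),$$
where $\Psi$ is a function on $\Gamma_M\backslash P_u(\mathbf R)\times\mathbf R^{J^+}$, bounded by $M^A$ and $M^A$-Lipschitz.

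*The sum over $z$.* Cut the box into boxes with sides of order $Q^{\eta/4}$. Apply Lemma A.1 to each, after conjugating $\Gamma_M$ back to $P_u(\mathbf Z)$. We get a partition into grids with sides at least $Q^{\delta_1}$, on each of which $\Psi$ varies by $O(M^AQ^{-\delta_1})$. The partition does not depend on $\ell$, and $\delta_1$ does not depend on $\kappa$.

Take $\kappa$ so small that $\ell^{k+2}\le Q^{\delta_1}$. Then $w_\ell$ has mean $1+O(1/\ell)$ on the whole box, and on each grid whose step is prime to $\ell$. By subtraction, its sum over the other grids is their cardinality, up to $O(1/\ell)$ times that of the box.

Each step is divisible by $O_\kappa(1)$ primes of $\mathcal L$. Hence the mean over $\ell$ of $|\sum_z\Psi\cdot(w_\ell-1)|$ is $O(M^AQ^{-\delta})$ times the cardinality of the box. There are at most $M^A\prod Q_i$ values of $x$ in all, and (10) finishes the proof. ∎

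### 2.5. Stabilizers and the counting theorem

**Lemma 2.5.1.** *Suppose $\Delta\ne\emptyset$. Let $y_0=\sigma(x)$, where $x_j=0$ for $j\in J^+$ and $x_i=\pm1$ otherwise. There exist a product $G_1\neq1$ of simple factors of $G$, independent of the signs, and an expanding pair $(\lambda,V)$ in $G_1$ such that $V$ fixes $y_0$.*

*Proof.* Let $\mathcal M$ be the sum of the nontrivial simple $G_1$-submodules of $\bigwedge\operatorname{Lie}G_1$. It suffices to arrange that $V$ projects nontrivially to each factor, and that $\lambda$ has positive weights on $\mathcal M^V$. Indeed, a subspace $E$ as in Definition 1.1.1 is then not an ideal. So $\bigwedge^{\dim E}E$ has a nonzero component in $\mathcal M^V$.

*First case: some $m_\alpha$ is divisible by some $x_j$ with $j\in J^+$.* Let $\lambda_0$ be a positive multiple of the fundamental coweight of $\alpha$. In $R'=R/(x_j:j\in J^+)$, give a weight vector of $R_n$ as degree the $\lambda_0$-weight of $x^n$ minus its own. By Lemma 2.1.2, this is a grading of the algebra $R'$, in nonnegative degrees.

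Compose the projection onto degree zero with $y_0$. This gives a rational point $y_1$ with the same coordinates $x_i$, on which all elements of positive degree vanish. The unipotent group with negative $\lambda_0$-weights changes a function only by terms of higher degree, so it fixes $y_1$.

In a nontrivial simple module of the factor $G_1$ containing $\alpha$, the vectors fixed by this group have negative $\lambda_0$-weight. Since $y_1\in P_u(\mathbf Q)y_0$, a conjugate of this group and of $\lambda_0^{-1}$ is the required pair.

*Second case: no $m_\alpha$ vanishes at $y_0$.* Put $O=\widetilde Gy_0$. Let $i\in\Delta$, and let $\alpha$ move $i$. An element of $\mathrm{SL}_2^\alpha$ takes $y_0$ to a point where $x_i$ vanishes but no other coordinate outside $J^+$ does. When $\alpha$ moves two indices, this uses $m_\alpha(y_0)\neq0$.

A $C$-invariant highest weight vector in the ring of regular functions on $O$ is a Laurent monomial in the $x_i$, $i\notin J^+$. By the preceding remark, its exponents on $\Delta$ are nonnegative. By (8), they vanish. The function is thus $\widetilde G$-invariant, and so constant.

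Let $\mathsf H$ be the identity component of $\{g\in G:gy_0\in Cy_0\}$. Regular functions on $G/\mathsf H$ are integral over those on $O/C$, hence constant. Thus every $\mathsf H$-fixed vector of a $G$-module is $G$-fixed. Since $\Delta\neq\emptyset$, we have $\mathsf H\ne G$. So $G/\mathsf H$ is not affine, and $\mathsf H$ is not reductive.

Write the radical of $\mathsf H$ as $T_1\ltimes V$ over $\mathbf Q$, and let $G_1$ be the normal subgroup of $G$ that it generates. It does not depend on the signs, because the points $y_0$ are conjugate under $\widetilde T(\overline{\mathbf Q})$. The group $V$ fixes $y_0$, because $\mathsf H$ acts on $Cy_0$ through a torus.

In any $G$-module, the vectors fixed by $T_1V$ form an $\mathsf H$-stable subspace, on whose determinant $\mathsf H$ acts trivially. That subspace is therefore $G$-stable, and $G_1$ acts trivially on it (compare [BB]). In particular $V$ projects nontrivially to each factor of $G_1$, since a torus fixes a nonzero vector of the Lie algebra of that factor.

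Finally we argue as in [SW]. The weights of $T_1$ on $\mathcal M^V$ satisfy no nontrivial relation with nonnegative integer coefficients. Otherwise a tensor product of weight vectors would be $G_1$-fixed, and so would each of its factors. Hence some cocharacter of $T_1$ is positive on all these weights. The sum $\lambda$ of its Galois conjugates is defined over $\mathbf Q$. ∎

**Theorem 2.5.2.** *In the setting of 2.2.4, every test function of complexity $M$ satisfies*
$$\mathcal N(f)=\mathcal V(f)+O(M^AQ^{-\delta}).$$

*Proof.* We use induction on the rank of $G$. By Lemma 2.3.2(i), we may assume that $Q$ is large and that $M<Q^\kappa$, for any fixed $\kappa>0$. We may also assume $f\ge0$.

If $\Delta=\emptyset$, then $Y$ is affine space and $f_p^0=\mathbf 1_{\mathbf Z_p^I}$. For an elementary function, $\mathcal N$ is a sum of Riemann sums over residue classes, with total error $O(M^AQ^{-\eta})$. Lemma 2.3.2(ii), with $D$ a small power of $Q$, gives the result.

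Suppose $\Delta\ne\emptyset$. Take $G_1$ and the finitely many expanding pairs from Lemma 2.5.1. Take $k_0$ from Theorem 1.1.3, valid for all of them. Choose $k$ in §2.4 large in terms of $k_0$, and then $\kappa$ small. Let $\ell\in\mathcal L$.

*The measures.* Let $y\in Y^\circ(\mathbf Q_\ell)$, and let $\Lambda\subset G(\mathbf Q_\ell)$ be a compact open subgroup. Let $\psi_{\Lambda,y}$ be the characteristic function of the open set $\Lambda C(\mathbf Z_\ell)y$, divided by its volume. These functions are compatible with averaging as $\Lambda$ varies. So there is a Radon measure $\mu_y$ on $[G]$ with
$$\Lambda\mu_y=(\Theta\psi_{\Lambda,y})\,m\quad\text{for all }\Lambda.$$
It satisfies $\mu_{gcy}=g\mu_y$ for $g\in G(\mathbf Q_\ell)$ and $c\in C(\mathbf Z_\ell)$.

Since $\ell\equiv-1\pmod{4e}$, every $\ell$-adic unit is plus or minus an $e$-th power. Each point in the support of $\psi_\ell$ is thus $\widetilde G(\mathbf Z_\ell)$-conjugate to a point $y=\sigma(x)$ that is congruent modulo $\ell^k$ to one of the points $y_0$.

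Let $u\in V(\mathbf Q_\ell)\cap G[k_0]$. As $uy_0=y_0$ and $k$ is large, $uy\equiv y\pmod{\ell^{k_0}}$. The two points have exactly the same coordinates $x_J$, and their other coordinates $x_i$ are units. By 2.1.4, $uy=by$ for some $b\in\widetilde B(\mathbf Z_\ell)$ congruent to $1$ modulo $\ell^{k_0}$. This is hypothesis (a) of Theorem 1.1.3 for $\mu_y$.

Lemma 2.3.3, applied to $\psi_{K,gy}$, gives hypothesis (b) after dividing $\mu_y$ by $O(M^AQ^\varepsilon)$. Apply the theorem and integrate over $y$. For $\phi$ as in that theorem, supported in a fixed compact set, we obtain
$$\int\phi\cdot\Theta\psi_\ell\,dm\ll M^AQ^\varepsilon\ell^{-\delta}.\tag{11}$$

*Pointwise values.* Put $N_1=N\cap G_1$. Let $n$ lie in the product of $N_1(\widehat{\mathbf Z})$ with a fixed compact subset of $N_1(\mathbf R)$, chosen so that this product covers $N_1(\mathbf A)/N_1(\mathbf Q)$. Let $\mathcal O$ be the product of the ball of radius $r<1$ in $G(\mathbf R)$ with the congruence subgroup of level $M^A$ of $G(\widehat{\mathbf Z})$.

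By the regularity of $\varphi$ and the proof of Lemma 2.3.3, $\Theta\psi_\ell$ varies by $O(rM^AQ^\varepsilon)$ on $\mathcal O$ and on $\mathcal On$. The sum over $G(\mathbf Q)$ of the right translates of $\mathbf 1_{\mathcal O}-\mathbf 1_{\mathcal On}$ is bounded and $K$-invariant. It is orthogonal to the $G_1(\mathbf A)$-invariant functions, because $G_1$ is normal. So (11) gives
$$|\Theta\psi_\ell(n)-\Theta\psi_\ell(1)|\ll M^AQ^\varepsilon\big(r+r^{-\dim G}\ell^{-\delta}\big).$$
Take $r$ to be a small negative power of $\ell$. Apply Proposition 2.4.1 to $f$ and to $f(n\,\cdot)$, which has complexity $M^A$. We get
$$\mathcal N(f)=\mathcal N(f(n\,\cdot))+O(M^AQ^{-\delta}).$$

*Descent.* Let $S'$ be the set of simple roots outside $G_1$, so that $N_{S'}=N_1$. The fibres of $\pi:Y^\bullet\to Y_{S'}^\bullet$ are the $N_1$-orbits. Unipotent groups have Tamagawa number $1$. Hence the mean of $\mathcal N(f(n\,\cdot))$ over $N_1(\mathbf A)/N_1(\mathbf Q)$ is $\mathcal N(\pi_*f)$.

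By Lemma 2.2.2, $\pi_*f$ is a test function on $Y_{S'}$, of complexity $M^A$ and with the same $\tau$. By Fubini's theorem, $\mathcal V(\pi_*f)=\mathcal V(f)$. The induction hypothesis finishes the proof. ∎

## 3. Application to spherical varieties

### 3.1. Holomorphy

Let $Y$ again be the spectrum of the Cox ring of $X$. Let $\mathcal T\subset Y$ be the universal torsor, under the Néron–Severi torus $T_{\rm NS}$. Put $\rho=\operatorname{rk}\operatorname{Pic}X$ and $\mathfrak a=\operatorname{Hom}(\operatorname{Pic}X,\mathbf R)$. For $t\in\mathfrak a$, write $t_i=\langle D_i,t\rangle$, $|t|=\max|t_i|$, and $e^t\in T_{\rm NS}(\mathbf R)$. Then $\chi(e^t)=e^{\langle-K_X,t\rangle}$.

The effective cone $\Lambda_{\rm eff}$ is generated by the $D_i$, and its dual is $\Lambda^*=\{t:t_i\ge0\text{ for all }i\}$. Let $e_1,\dots,e_m$ generate the extremal rays of $\Lambda^*$, and put
$$\mathsf X(\lambda)=\int_{\Lambda^*}e^{-\langle\lambda,t\rangle}dt,$$
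with $dt$ normalized by the lattice dual to $\operatorname{Pic}X$.

Fix adelic metrics on a basis of $\operatorname{Pic}X$. Any given metric on a nontrivial line bundle arises from such a choice. The metrics define maps $h_v:\mathcal T(\mathbf Q_v)\to\mathfrak a$ such that $H_L(x)=\exp\sum_v\langle L,h_v(y)\rangle$ for every rational point $y$ above $x$. Enlarge $M_0$ so that $h_p=0$ on $\mathcal T(\mathbf Z_p)$ for $p\nmid M_0$. The shifted height zeta function is
$$Z(\lambda)=\sum_{x\in U(\mathbf Q)}H_{-K_X+\lambda}(x)^{-1},\qquad\lambda\in(\operatorname{Pic}X)_{\mathbf C}.$$

**Lemma 3.1.1.** *The functions $f_p=\mathbf 1_{\mathcal T(\mathbf Z_p)}$ form a system of weights.*

*Proof.* The complement of $\mathcal T$ has codimension at least two. Hence $f_p$ and $f_p^0$ differ on a set of volume $O(p^{-2})$. By resolution of singularities, for small $\delta$ the integral of $|\Pi|_p^{-\delta}$ over the integral points of the smooth locus is bounded uniformly in $p$. Hölder's inequality gives (7). ∎

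**3.1.2.** We cut the sum into translated boxes of heights, as is done in [TTT]. For $p\mid M_0$, choose a compact open set $\mathcal F_p\subset\mathcal T(\mathbf Q_p)$ that meets each fibre in one $T_{\rm NS}(\mathbf Z_p)$-orbit. For other $p$, put $\mathcal F_p=\mathcal T(\mathbf Z_p)$. Each point of $U(\mathbf Q)$ has $2^\rho$ lifts lying in every $\mathcal F_p$.

Choose a smooth compactly supported $\vartheta\ge0$ on $\mathfrak a$, of integral $1$. Put
$$\varphi_\lambda=\vartheta(h_\infty)\,e^{\langle K_X-\lambda,h_\infty\rangle}\prod_{p\mid M_0}\mathbf 1_{\mathcal F_p}\,e^{\langle K_X-\lambda,h_p\rangle},$$
$$E_\lambda(t)=2^{-\rho}\chi(e^t)^{-1}\sum_{y\in Y^\bullet(\mathbf Q)}\varphi_\lambda(e^{-t}y,y)\prod_{p\nmid M_0}f_p(y).$$
For each $t$ this is a finite sum, entire in $\lambda$. In what follows, implied constants are locally uniform in $\operatorname{Re}\lambda$, and exponents do not depend on $\lambda$.

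**Proposition 3.1.3.** *The function $E_\lambda$ is supported within a bounded distance of $\Lambda^*$, and $E_\lambda(t)\ll e^{\varepsilon|t|}$. If $\operatorname{Re}\lambda$ is interior to $\Lambda_{\rm eff}$, then $Z(\lambda)$ converges absolutely and*
$$Z(\lambda)=\int_{\mathfrak a}E_\lambda(t)e^{-\langle\lambda,t\rangle}dt.\tag{12}$$

*Proof.* In a nonzero term, $x_i(y)$ is a nonzero rational number with bounded denominator, and $|x_i(y)|\ll e^{t_i}$. So $t_i\ge-A$ for all $i$. The bound comes from Lemma 2.3.1, and (12) follows by integrating term by term. ∎

### 3.2. Meromorphic continuation

Let $\tau(X)=\tau_\infty(X(\mathbf R))\prod_p(1-1/p)^\rho\,\tau_p(X(\mathbf Q_p))$ be Peyre's Tamagawa number [Pe].

**Proposition 3.2.1.** *Fix $\eta>0$ and a partition $I=I^0\sqcup I^+$ with $I^+\neq\emptyset$. Let $t=t^0+t^+$, where $t^+\neq0$, $t_i^+=0$ on $I^0$, and $t_i^+\ge\eta|t^+|$ on $I^+$. Put $Q=e^{|t^+|}$ and $M=(2+|\lambda|)e^{|t^0|}$. For every $D\ge1$,*
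$$E_\lambda(t)=\mathcal V_\lambda(t^0,D)+O\big(M^A(Q^\varepsilon D^{-\delta}+D^AQ^{-\delta})\big),\tag{13}$$
*where $\mathcal V_\lambda(t^0,D)$ does not depend on $t^+$. Moreover:*

*(i) if $I^0=\emptyset$, then $\mathcal V_\lambda(0,D)\to\tau(X)$ as $\lambda\to0$ and $D\to\infty$;*

*(ii) there is a nonempty open set of $t^0$ on which $\mathcal V_\lambda(t^0,D)\gg1$, for real $\lambda$ and large $D$.*

*Proof.* Let $S'$ be the set of simple roots that move no index of $I^0$. The local structure theorem for $F_0=\prod_{i\in I^0}x_i$ writes each point of $Y_{F_0}$ uniquely as $y=u\,\iota(z)$. Here $u\in N_{S'}$, $z\in Y_{S'}$, and $\iota$ is a $C$-equivariant section.

Consider a term of $E_\lambda(t)$, and put $s=x_{I^0}(y)$. The coordinates of $s$ are nonzero, have bounded denominators, and are $O(M)$. Let $M_s$ be $M_0$ times the absolute value of the product of their numerators.

The map $y\mapsto u$ is regular on $Y_{F_0}$ and $C$-invariant. Evaluating it at $e^{-t}y$ bounds $u$ by $M^A$ at infinity. The denominators of $u$ divide a fixed power of $M_s$. So at most $M^A$ pairs $(s,u)$ occur.

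For each $s$, restrict the sum to $\prod_{p\mid M_s}|\Pi(y)|_p\ge1/D$. Also insert a Lipschitz cutoff which increases from $0$ to $1$ as $D|\Pi(e^{-t}y)|$ goes from $1$ to $2$. By Lemma 2.3.1 and the local integrability of $|\Pi|^{-\delta}$ on $\mathcal T$, the error is $O(M^AQ^\varepsilon D^{-\delta})$.

Fix $(s,u)$. For $p\nmid M_s$ we have $f_p(u\,\iota(z))=\pi_*f_p(z)$ on the fibre over $s$. The quotient of $\omega$ by the product of $du$ with the volume form of $Y_{S'}$ is a unit on $Y_{F_0}$, hence a monomial in $x_{I^0}$. So the two characters $\chi$ agree at $\tau=e^{t^+}$.

The remaining sum over $z$ is therefore $\mathcal N(f_{s,u})$, for a test function $f_{s,u}$ on $Y_{S'}$ of complexity at most $(MD)^A$. On this cone $I^0\subset J$. A rational approximation to $t^+$, with the same vanishing coordinates, provides (8). Theorem 2.5.2 now gives (13), with
$$\mathcal V_\lambda(t^0,D)=2^{-\rho}\sum_{s,u}\mathcal V(f_{s,u}).$$

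In case (i) there is a single term. It tends to $2^{-\rho}\int\varphi_0\cdot\prod_{p\nmid M_0}\int f_p$. The quotient of $e^{\langle K_X,h_v\rangle}|\omega|_v$ by the measure $\prod|d\tau_k/\tau_k|_v$ of $T_{\rm NS}(\mathbf Q_v)$ is Peyre's measure $\tau_v$, up to constants whose product is $1$ [Sa]. The fibre integrals are $2^\rho$ at infinity and $(1-1/p)^\rho$ at $p$. This proves (i).

For (ii), all the terms are nonnegative and increase with $D$. Choose $y_1\in Y^\bullet(\mathbf Q)$ lying in every $\mathcal F_p$, and a small ball of $t^0$ on which $\vartheta(h_\infty(y_1)-t^0)\gg1$. The term with the pair $(s,u)$ of $y_1$ is bounded below, by 2.2.4. ∎

**Corollary 3.2.2.** *Fix $e\in\Lambda^*\setminus\{0\}$ and $\eta>0$. Suppose that $t_i\ge\eta|t|$ whenever $\langle D_i,e\rangle>0$. Then, for $|\theta|\le1$,*
$$E_\lambda(t+\theta e)-E_\lambda(t)\ll(1+|\lambda|)^Ae^{-\delta|t|}.$$

*Proof.* We may assume that $|t|$ is large and that all $t_i\ge-A$. Choose $\eta=\eta_0>\eta_1>\dots>\eta_{|I|+1}$, each sufficiently small in terms of the preceding one. For some $k$, no $t_i/|t|$ lies in $[\eta_{k+1},\eta_k)$. Let $I^+=\{i:t_i\ge\eta_k|t|\}$.

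Choose $t^0\in\mathfrak a$ with the same coordinates as $t$ on $I^0$, and with $|t^0|\ll1+\eta_{k+1}|t|$. Since $e$ vanishes on $I^0$, Proposition 3.2.1 applies to both $t$ and $t+\theta e$, with the same $t^0$ and with parameter $\eta_k/4$. Take for $D$ the same small power of $e^{|t|}$ in both cases. The main terms cancel, and the choice of $\eta_{k+1}$ absorbs the factor $e^{A|t^0|}$. ∎

**Theorem 3.2.3.** *Let $X$ be a smooth projective split spherical variety over $\mathbf Q$ satisfying (S). There exist $\delta>0$ and $A$ such that*
$$Z(\lambda)\prod_{k=1}^m\frac{\langle\lambda,e_k\rangle}{1+\langle\lambda,e_k\rangle}$$
*extends holomorphically to the tube $\operatorname{dist}(\operatorname{Re}\lambda,\Lambda_{\rm eff})<\delta$. It is $O((1+|\operatorname{Im}\lambda|)^A)$ there, locally uniformly in $\operatorname{Re}\lambda$. For $\lambda$ interior to $\Lambda_{\rm eff}$,*
$$\lim_{s\to0^+}\frac{Z(s\lambda)}{\mathsf X(s\lambda)}=\tau(X).$$

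*Proof.* A point $t$ at bounded distance from $\Lambda^*$ has the form $\sum c_ke_k+O(1)$, with $c_k\ge0$. If $|t|$ is large and $c_k$ is the largest coefficient, Corollary 3.2.2 applies to $e_k$ at all points within a bounded distance of $t$, with a fixed $\eta$. This has two consequences.

First, subtract from $t$ the generator with the largest coefficient, and repeat. The errors are summable, so $E_\lambda(t)\ll(1+|\lambda|)^A$.

Second, put $\nabla_kE(t)=E(t)-\int_0^1E(t-\theta e_k)\,d\theta$. These operators commute, so
$$\nabla_1\cdots\nabla_mE_\lambda(t)\ll(1+|\lambda|)^Ae^{-\delta|t|}.$$
This function is supported near $\Lambda^*$. Its integral against $e^{-\langle\lambda,t\rangle}$ is therefore holomorphic, with polynomial growth, on a tube of the stated form. By (12), that integral equals
$$Z(\lambda)\prod_kq(\langle\lambda,e_k\rangle),\qquad q(z)=1-\int_0^1e^{-\theta z}d\theta .$$
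On $\operatorname{Re}z\ge0$, the only zero of $q$ is a simple zero at $0$. Also $q(z)\to1$ as $|z|\to\infty$ with $\operatorname{Re}z\ge-1$. Hence $z/((1+z)q(z))$ is holomorphic and bounded on $\operatorname{Re}z>-\delta$. This proves the continuation and the bound.

Finally,
$$s^\rho Z(s\lambda)=\int E_{s\lambda}(t/s)\,e^{-\langle\lambda,t\rangle}dt.$$
As $s\to0^+$, the function $E_{s\lambda}(t/s)$ tends to $0$ outside $\Lambda^*$. In the interior of $\Lambda^*$ it tends to $\tau(X)$, by Proposition 3.2.1(i) with $D$ a small power of $Q$. It is bounded, so dominated convergence gives the limit. ∎

**Corollary 3.2.4.** *Let $X$ be as in Theorem 3.2.3, and let $L$ be any big line bundle with an adelic metric. There exist $\delta>0$ and a polynomial $P$ of degree exactly $b(L)-1$ such that*
$$N_U(L,H)=H^{a(L)}P(\log H)+O(H^{a(L)-\delta}).$$
*For $L=-K_X$, the leading coefficient of $P$ is Peyre's constant*
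$$\frac{\mathsf X(-K_X)\,\tau(X)}{(\rho-1)!}.$$

*Proof.* Put $a=a(L)$ and $b=b(L)$. Since $X$ is rational, $a>0$. By Theorem 3.2.3, the series $Z(sL+K_X)$ continues to $\operatorname{Re}s>a-\delta$, with polynomial growth and with no pole other than $s=a$.

We determine the order of this pole by letting $s\to a^+$ through real values. The face $\Phi=\Lambda^*\cap(aL+K_X)^\perp$ has dimension $b$. Since $E_\lambda$ is bounded,
$$Z(sL+K_X)\ll\mathsf X(sL+K_X)\ll(s-a)^{-b}.$$
Let $I^+$ be the set of $i$ such that $t_i$ does not vanish identically on $\Phi$. By Proposition 3.2.1(ii), $E_{sL+K_X}(t^0+t^+)\gg1$ when $t^0$ lies in a fixed ball and $t^+$ is large in a fixed closed $b$-dimensional subcone of the relative interior of $\Phi$. By (12), this gives $Z(sL+K_X)\gg(s-a)^{-b}$. So the order is $b$.

We conclude by Landau's Tauberian theorem (see [PTZ], or [CLT, Appendix A]). A Dirichlet series with nonnegative coefficients and these analytic properties has summatory function $H^aP(\log H)+O(H^{a-\delta'})$ for some $\delta'>0$. The polynomial $P$ has degree $b-1$, and its leading coefficient is the leading Laurent coefficient divided by $a(b-1)!$. For $L=-K_X$, that Laurent coefficient is given by Theorem 3.2.3. ∎

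## Appendix. Polynomial sequences on nilmanifolds

We prove the partition lemma used in §2.4. It is a version in several variables of [GT, Theorem 1.1], and the proof follows theirs.

A *grid* of step $d$ and sides $H_j$ is a set $z_0+d\prod_j\{0,\dots,H_j-1\}\subset\mathbf Z^n$.

**Lemma A.1.** *Fix a lattice $\Gamma$ in a simply connected nilpotent Lie group $\mathsf N$, a Riemannian metric on $\Gamma\backslash\mathsf N$, and integers $n,k$. There is $\delta>0$ with the following property. Let $g:\mathbf Z^n\to\mathsf N$ be such that $\log g$ is a polynomial of degree at most $k$. For large $H$, every grid with sides at least $H$ has a partition into grids with sides at least $H^\delta$, on each of which $\Gamma g$ has diameter $O(H^{-\delta})$.*

*Proof.* On each grid we use its own coordinates.

First consider a real polynomial of degree $k$. We claim that there is such a partition, on each part of which the polynomial is the sum of one with integer coefficients and one of oscillation $O(H^{-\delta})$.

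Let $\theta_i$ be the coefficients of degree $k$. By the theorem on small fractional parts [Sc], there is $1\le d\le H^{1/2}$ with $\|d^k\theta_i\|\ll H^{-c}$ for all $i$, where $0<c<1/2$ is fixed. Cut the grid into grids of step $d$ with sides of order $H^{c/2k}$. On each of them, the part of degree $k$ is an integral polynomial plus a polynomial of size $O(H^{-c/2})$. The rest has lower degree, and the claim follows by induction on $k$.

Now use induction on $\dim\mathsf N$. Choose a rational normal subgroup $\mathsf N'$ of codimension one, and $\exp\xi\in\Gamma$ generating $\Gamma/(\Gamma\cap\mathsf N')$. Apply the claim to the image of $g$ in $\mathsf N/\mathsf N'=\mathbf R\xi$. On each part we may write
$$g=\exp(p_1\xi)\,g'\,\exp(p_2\xi).$$
Here $p_1$ is integral, $p_2$ is bounded with oscillation $O(H^{-\delta})$, and $g'$ is a polynomial map to $\mathsf N'$ of bounded degree. Then $\Gamma g=\Gamma g'\exp(p_2\xi)$. Apply the induction hypothesis to $g'$, and use the compactness of $(\Gamma\cap\mathsf N')\backslash\mathsf N'$. ∎

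## References

- [BB] F. Bien, A. Borel, *Sous-groupes épimorphiques des groupes linéaires algébriques I, II*, C. R. Acad. Sci. Paris 315 (1992).
- [BBDG] V. Blomer, J. Brüdern, U. Derenthal, G. Gagliardi, *The Manin–Peyre conjecture for smooth spherical Fano varieties of semisimple rank one*, Forum Math. Sigma 12 (2024).
- [BHZ] T. Bénard, W. He, H. Zhang, *Khintchine dichotomy and Schmidt estimates for self-similar measures on $\mathbf R^d$*, arXiv:2508.09076.
- [BM] V. Batyrev, Yu. Manin, *Sur le nombre des points rationnels de hauteur bornée des variétés algébriques*, Math. Ann. 286 (1990).
- [Br] M. Brion, *The total coordinate ring of a wonderful variety*, J. Algebra 313 (2007).
- [BT] V. Batyrev, Yu. Tschinkel, *Manin's conjecture for toric varieties*, J. Algebraic Geom. 7 (1998).
- [Ch] M. Christ, *The optimal constants in Hölder–Brascamp–Lieb inequalities for discrete Abelian groups*, arXiv:1307.8442.
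- [CLT] A. Chambert-Loir, Yu. Tschinkel, *Fonctions zêta des hauteurs des espaces fibrés*, in *Rational points on algebraic varieties*, Progr. Math. 199 (2001).
- [FMT] J. Franke, Yu. Manin, Yu. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. 95 (1989).
- [GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. ENS 11 (1978).
- [GO] A. Gorodnik, H. Oh, *Rational points on homogeneous varieties and equidistribution of adelic periods*, Geom. Funct. Anal. 21 (2011).
- [GT] B. Green, T. Tao, *Yet another proof of Szemerédi's theorem*, arXiv:1002.2254.
- [K1] F. Knop, *The Luna–Vust theory of spherical embeddings*, Proc. Hyderabad Conference on Algebraic Groups (1991).
- [K2] F. Knop, *The asymptotic behavior of invariant collective motion*, Invent. Math. 116 (1994).
- [KT] D. Kleinbock, G. Tomanov, *Flows on S-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007).
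- [Lin] Z. Lin, *Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups*, arXiv:2511.15696.
- [LR] C. Le Rudulier, *Points algébriques de hauteur bornée*, thesis, Université de Rennes 1 (2014).
- [Lu] D. Luna, *Variétés sphériques de type A*, Publ. Math. IHÉS 94 (2001).
- [Oh] H. Oh, *Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants*, Duke Math. J. 113 (2002).
- [Pe] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. 79 (1995).
- [PTZ] L. Pierce, C. Turnage-Butterbaugh, A. Zaman, *A guide to Tauberian theorems for arithmetic applications*, arXiv:2504.16233.
- [Sa] P. Salberger, *Tamagawa measures on universal torsors and points of bounded height on Fano varieties*, Astérisque 251 (1998).
- [Sc] W. M. Schmidt, *Small fractional parts of polynomials*, CBMS Regional Conf. Ser. Math. 32 (1977).
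- [ST] M. Strauch, Yu. Tschinkel, *Height zeta functions of toric bundles over flag varieties*, Selecta Math. 5 (1999).
- [STT] J. Shalika, R. Takloo-Bighash, Yu. Tschinkel, *Rational points on compactifications of semi-simple groups*, J. Amer. Math. Soc. 20 (2007).
- [SW] N. Shah, B. Weiss, *On actions of epimorphic subgroups on homogeneous spaces*, Ergodic Theory Dynam. Systems 20 (2000).
- [Ti] D. Timashev, *Homogeneous spaces and equivariant embeddings*, Encyclopaedia Math. Sci. 138 (2011).
- [TTT] R. Takloo-Bighash, S. Tanimoto, Yu. Tschinkel, *Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces*, arXiv:2612.37749.
- [V] A. Venkatesh, *Sparse equidistribution problems, period bounds and subconvexity*, Ann. of Math. 172 (2010).
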